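\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\newcommand\eps{\varepsilon}
\newcommand\F{\mathbb{F}}
\newcommand\Z{\mathbb{Z}}
\DeclareMathOperator{\view}{view}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{On the Hardness of Approximating the Girth\\ within Any Constant Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The length of a shortest cycle in an undirected graph, its girth, can be $k$-approximated in $\tilde O(m^{1+1/k})$ time. Abboud, Bringmann, Khoury and Zamir (STOC 2022) left open whether some constant factor can be achieved in $m^{1+o(1)}$ time. Their short cycle removal technique settles the same question for distance oracles, but for the girth it only excludes factors below $5/3$.

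Under standard hypotheses, we exclude every constant factor, in both undirected and directed graphs.
\begin{itemize}
\item In sparse undirected unweighted graphs, a $k$-approximation requires $m^{1+1/(64k+7)-o(1)}$ time under the Hyperclique Hypothesis. The best possible running time is therefore $m^{1+\Theta(1/k)}$.
\item In directed unweighted graphs, a $k$-approximation requires $m^{1+1/(4k-1)-o(1)}$ time under the hypothesis that detecting long directed cycles takes quadratic time.
\end{itemize}
Both reductions share a feature with the roundtrip diameter lower bounds of Abboud, Dalirrooyfard, Li and Vassilevska Williams: a round trip can check the same witness twice, in two separate copies of the instance. With this redundancy we do not need to remove all the unintended short cycles, because those that remain still contain a witness.
\end{abstract}

\section{Introduction}

The girth of a graph is the length of its shortest cycle. Finding it is one of the oldest problems in graph algorithms \cite{IR78}, and a long line of work has studied how much time can be saved by settling for an approximation \cite{IR78,LL09,RV12,DKS17,KRSVZ22}.

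All graphs in this paper are unweighted, with $n$ vertices and $m$ edges, and $g$ denotes the girth. For undirected graphs, the main upper bounds are:
\begin{enumerate}
\item a breadth-first search from every vertex, which finds $g$ exactly in $O(mn)$ time,
\item the algorithm of Itai and Rodeh \cite{IR78}, which finds a cycle of length at most $g+1$ in $O(n^2)$ time, and
\item the scheme of Kadria, Roditty, Sidford, Vassilevska Williams and Zwick \cite{KRSVZ22}, which for every integer $k\ge1$ finds a cycle of length at most $2k\lceil g/2\rceil$ in $\tilde O(n^{1+1/k})$ time.
\end{enumerate}
Subdividing every edge makes the girth even, so the last result gives a $k$-approximation in $\tilde O(m^{1+1/k})$ time. This running time is almost linear only when the approximation factor is unbounded.

Much less is known about lower bounds. A $(4/3-\eps)$-approximation can detect triangles. Abboud, Bringmann, Khoury and Zamir \cite{ABKZ22} introduced \emph{short cycle removal} and used it to prove a super-linear conditional lower bound for $(5/3-\eps)$-approximation. For distance oracles, their technique excludes every constant stretch. There it is enough to remove most of the short cycles, since the remaining ones spoil only a few queries. For the girth, one surviving short cycle spoils the answer, and they left the following question open.

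\begin{center}
\emph{Can the girth be approximated within some constant factor in $m^{1+o(1)}$ time?}
\end{center}

\paragraph*{The Undirected Trade-off is Necessary.}
Our main result is a conditional negative answer. We reduce from the following generalization of triangle detection.

\begin{definition}[$r$-Simplex]
The input consists of disjoint sets $U_0,\dots,U_{r-1}$ of $N$ vertices each, and sets of hyperedges $E_i\subseteq\prod_{j\ne i}U_j$ for $0\le i<r$. Decide whether there is a \emph{simplex}: a tuple $x\in\prod_j U_j$ such that $(x_j)_{j\ne i}\in E_i$ for every $i$.
\end{definition}

This is the problem of finding an $r$-clique in an $(r-1)$-uniform hypergraph. Brute force takes $O(N^r)$ time, and for $r=3$ fast matrix multiplication does better. The Hyperclique Hypothesis of Lincoln, Vassilevska Williams and Williams \cite{LVW18} says that such speedups do not extend to hypergraphs. We need only the following case of it.

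\begin{hypothesis}[\cite{LVW18}]\label{hyp:simplex}
For every $r\ge4$ and $\delta>0$, no randomized algorithm solves $r$-Simplex in $O(N^{r-\delta})$ time.
\end{hypothesis}

A counterexample for a given $r$ would yield an exponential improvement over exhaustive search for Max-$(r-1)$-SAT \cite{LVW18}.

\begin{theorem}\label{thm:undirected}
Let $r\ge3$ and $k\ge1$ be integers, and let
\[
0\le\gamma<\frac1{4r^2k+2r-1}.
\]
If the girth of undirected unweighted graphs can be $k$-approximated in $O(m^{1+\gamma})$ time, then $r$-Simplex has a randomized $O(N^{r-\delta})$ time algorithm for some $\delta>0$.

In particular, under Hypothesis~\ref{hyp:simplex}, a $k$-approximation requires $m^{1+1/(64k+7)-o(1)}$ time.
\end{theorem}

Together with \cite{KRSVZ22}, this determines the optimal exponent to be $1+\Theta(1/k)$. The constant inside the $\Theta$ remains open. The same conclusion follows if Hypothesis~\ref{hyp:simplex} holds for even one value of $r$. The case $r=3$ is also informative: the reduction is combinatorial, so a combinatorial constant-factor approximation in $m^{1+o(1)}$ time would give truly subcubic combinatorial algorithms for triangle detection, and hence for Boolean matrix multiplication \cite{VW18}.

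\paragraph*{Directed Graphs Need a Trade-off Too.}
In directed graphs, there is a $2$-approximation in $\tilde O(m\sqrt n)$ time \cite{DV20,CL21}, a $4$-approximation in $\tilde O(mn^{1/3})$ time \cite{HJVX24}, and an $O(k\log k)$-approximation in $\tilde O(m^{1+1/k})$ time \cite{CLRS20}. Dalirrooyfard and Vassilevska Williams \cite{DV20} showed that factors below $2$ require $m^{2-o(1)}$ time under the next hypothesis. It is usually called the $k$-Cycle Hypothesis; we reserve the letter $k$ for the approximation factor.

\begin{hypothesis}[\cite{LVW18,AHRVW19}]\label{hyp:cycle}
For every $\delta>0$ there is an integer $c\ge3$ such that no randomized algorithm detects a $c$-cycle in a directed $m$-edge graph in $O(m^{2-\delta})$ time.
\end{hypothesis}

We show that the same hypothesis gives a super-linear bound for every constant factor.

\begin{theorem}\label{thm:directed}
Under Hypothesis~\ref{hyp:cycle}, for every integer $k\ge1$ and every $0\le\gamma<1/(4k-1)$, no algorithm can $k$-approximate the girth of a directed unweighted graph in $O(m^{1+\gamma})$ time.
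\end{theorem}

To our knowledge, Theorems~\ref{thm:undirected} and~\ref{thm:directed} are the first super-linear lower bounds for the girth that hold for arbitrarily large constant factors.

\subsection{Related Work}

A related reduction from a cycle problem appears in the work of Abboud, Dalirrooyfard, Li and Vassilevska Williams \cite{ADLV23} on roundtrip diameter. Their reduction from All-Nodes $k$-Cycle has a forward and a backward copy of the input, and a cycle through a vertex $a$ becomes a round trip between two copies of $a$ that follows this cycle once in each copy. They use the two copies to enlarge the gap for the diameter. We use a similar double traversal to control unintended cycles.

The closest result is that of \cite{ABKZ22}, discussed above. Short cycle removal was later strengthened, with $3$SUM as the starting problem, by Abboud, Bringmann and Fischer \cite{ABF23} and by Jin and Xu \cite{JX23}. The idea of checking the constraints of a hyperclique along the edges of a cycle comes from \cite{LVW18}, where it is used for exact problems.

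Our undirected construction is modeled on classical objects from geometric group theory: graph products of groups \cite{Gre90} and right-angled hyperbolic buildings \cite{Bou97}. The property we need resembles Greendlinger's lemma from small cancellation theory (see \cite{LS77}), by which a contractible cycle contains most of the boundary of some face. We give a finite random construction with a direct proof, and use no theorem from this literature.

\subsection{Organization}

Section~\ref{sec:prelims} fixes conventions. In Section~\ref{sec:directed} we prove Theorem~\ref{thm:directed}, which shows the double traversal in its simplest form. Section~\ref{sec:overview} explains what more is needed for undirected graphs. Section~\ref{sec:host} contains the main construction, and Section~\ref{sec:reduction} derives Theorem~\ref{thm:undirected} from it. Appendix~\ref{sec:oracles} records a consequence for distance oracles.

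\section{Preliminaries}\label{sec:prelims}

We work on a word RAM that can sample uniformly random integers. A $k$-approximation outputs, with probability at least $2/3$, a number $\hat g$ with $g\le\hat g\le kg$. A graph without cycles has girth $\infty$. Taking the median of $O(\log N)$ runs reduces the error probability to any inverse polynomial in $N$. We discard isolated vertices, so $n\le 2m$. The parameters $c,k,r,\ell$ are constants, and $O(\cdot)$ may hide a dependence on them.

For the directed case we use the standard greedy construction of graphs with large girth (cf.\ \cite{ES63}).

\begin{lemma}\label{lem:greedy}
For integers $k\ge1$ and $D\ge2$, one can construct in $O(D^{4k-1})$ time a simple graph with $5D^{2k-1}$ nodes, $D^{2k}$ edges and girth greater than $2k$.
\end{lemma}
\begin{proof}
Add edges one at a time, keeping all degrees at most $D$. While there are fewer than $D^{2k}$ edges, fewer than $2D^{2k-1}$ nodes have degree $D$. Take a node $x$ of smaller degree. Fewer than $2D^{2k-1}$ nodes are within distance $2k-1$ of $x$. So some node $y$ of degree less than $D$ is at distance at least $2k$ from $x$, and we add the edge $\{x,y\}$. A breadth-first search finds $y$ in $O(D^{2k-1})$ time.
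\end{proof}

\section{Directed $k$-approximation hardness from Cycle Detection}\label{sec:directed}

Suppose we look for a $c$-cycle in a graph with layers $V_1,\dots,V_c$. A NO instance may still have a $2c$-cycle, which leads from some $a\in V_1$ to another $b\in V_1$ and back. This is why the direct reduction stops at factor $2$.

As in \cite{ADLV23}, we let the round trip of each $a\in V_1$ pass through two copies of the graph. The difference is that we have many copies, and each $a$ gets its own pair of them. These pairs are the edges of a graph of large girth.

\begin{proof}[Proof of Theorem~\ref{thm:directed}]
Let $G$ be a directed graph with $m$ edges, in which we want to detect a $c$-cycle. By color coding \cite{AYZ95}, at the cost of a constant number of repetitions, we may assume that $G$ has layers $V_1,\dots,V_c$ and that every edge leads from a layer to the cyclically next one.

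\paragraph*{The graph.}
Let $H$ be given by Lemma~\ref{lem:greedy} with $D=\lceil(2m)^{1/(2k)}\rceil$. Assign a distinct edge of $H$ to each $a\in V_1$. The graph $G'$ consists of the following.
\begin{itemize}
\item For every node $x$ of $H$, a copy $G_x$ of the acyclic graph $G[V_2\cup\dots\cup V_c]$.
\item For every $a\in V_1$ with assigned edge $\{x,y\}$, two vertices $a_{xy}$ and $a_{yx}$. The vertex $a_{xy}$ has an edge from each in-neighbor of $a$ in $G_x$, and an edge to each out-neighbor of $a$ in $G_y$. For $a_{yx}$ we exchange $x$ and $y$.
\end{itemize}

\paragraph*{YES case.}
Suppose $a\in V_1$ lies on a $c$-cycle. Following this cycle in $G_y$ leads from $a_{xy}$ to $a_{yx}$, and following it in $G_x$ leads back. So $G'$ has girth at most $2c$.

\paragraph*{NO case.}
We show that if $G'$ has a cycle of length at most $2kc$, then $G$ has a $c$-cycle. Such a cycle visits between $1$ and $2k$ copies of vertices of $V_1$. Reading $a_{xy}$ as a step from $x$ to $y$, we get a closed walk in $H$ with that many steps. Since $H$ has girth greater than $2k$, the edges of the walk form a tree. At a node $y$ that is farthest in this tree from the start of the walk, a step from some $x$ to $y$ is followed by a step from $y$ to $x$. Only one vertex $a$ is assigned the edge $\{x,y\}$. Hence there is a path from $a_{xy}$ through $G_y$ to $a_{yx}$, and it corresponds to a $c$-cycle through $a$ in $G$.

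\paragraph*{Runtime.}
The graph $G'$ has $O(m^{2-1/(2k)})$ edges and is built within the same time bound. By the two cases above, a $k$-approximation of its girth is at most $2kc$ exactly when $G$ has a $c$-cycle. So we detect $c$-cycles in time $O(m^{(2-1/(2k))(1+\gamma)})$. For $\gamma<1/(4k-1)$ this exponent is less than $2$. It does not depend on $c$, so Hypothesis~\ref{hyp:cycle} fails.
\end{proof}

\section{Hardness Reduction for Undirected Girth}

\subsection{Overview}\label{sec:overview}

The proof above relies on each copy $G_x$ being acyclic. Without directions the copies are full of short cycles, so we cannot copy large pieces of the input. Instead we build one \emph{host graph} that does not depend on the input, and the input only decides which of its edges to keep.

Every candidate tuple $x=(x_0,\dots,x_{r-1})$ should have its own short cycle in the host, with each edge checking one of the $r$ constraints. The $i$-th constraint does not involve $x_i$. Hence $q$ candidates that differ only in $x_i$ can share the edge that checks it. The host then has about $q$ times fewer edges than there are candidates, and this saving is the source of the lower bound.

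Sharing has a price. If two candidate cycles share an edge, their other edges form a short cycle as well, and no design of the host can prevent this. If each constraint is checked only once, this cycle may survive although both candidates violate the constraint on the shared edge.

The double traversal solves this problem. We give each candidate a cycle of length $2r$ that checks the constraints in the order $0,\dots,r-1,0,\dots,r-1$. Now any $r$ consecutive edges of this cycle certify a simplex. In particular, the cycle formed by two candidates that share an edge survives only if both are simplices.

It remains to arrange that \emph{every} short cycle contains $r$ consecutive edges of one candidate. We split a candidate into $2r$ coordinates, one for each edge of its cycle. The candidates sharing the $i$-th edge form a line along which only coordinate $i$ varies. The direction of this line is a random function of the coordinates other than $i-1,i,i+1$. Because it ignores the two neighboring coordinates, lines of consecutive types fit together into planes, which serve as the vertices. Because it depends on all the others, a walk that keeps switching between candidates keeps meeting new random directions, and is unlikely to close up.

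\subsection{A host graph whose short cycles are honest}\label{sec:host}

Fix integers $r\ge3$ and $\ell\ge2$, and let $L=2r$. For a prime $q$, let
\[
K=\F_q^{\,\ell+1},\qquad \Omega=K^L.
\]
We call the elements of $\Omega$ \emph{points}, and we index their coordinates by $\Z_L$.

\begin{definition}
A \emph{host} is an undirected multigraph in which every edge has a \emph{type} $i\in\Z_L$ and is labeled by a set of $q$ points that differ only in coordinate $i$. We say that these points \emph{lie on} the edge. A cycle is \emph{honest} if some point lies on $r$ of its edges whose types are $i,i+1,\dots,i+r-1$ for some $i$.
\end{definition}

Two parallel edges count as a cycle of length $2$, which is never honest. The following is our main technical lemma.

\begin{lemma}\label{lem:host}
For every sufficiently large prime $q$, a randomized algorithm constructs in $O(|\Omega|q^\ell)$ time a host $X$ with at most $L|\Omega|/q$ edges such that:
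\begin{enumerate}
\item For each fixed point $\omega$, with probability at least $9/10$, there is an $L$-cycle in $X$ such that $\omega$ lies on all of its edges.
\item With probability $1$, every cycle of $X$ of length at most $\ell$ is honest. In particular, $X$ is a simple graph.
\end{enumerate}
\end{lemma}

\begin{proof}
Say that $j\in\Z_L$ is \emph{far} from $i$ if $j\notin\{i-1,i,i+1\}$. Since $r\le L-2$, the indices $i\pm w$ are far from $i$ whenever $2\le w\le r$. For a point $\omega$, let $\view_i(\omega)\in K^{L-3}$ be the list of its coordinates whose index is far from $i$.

Choose functions $v_i:K^{L-3}\to K\setminus\{0\}$ for $i\in\Z_L$, with all values uniform and independent. For $t\in\F_q$, the \emph{move} $T_i^t:\Omega\to\Omega$ replaces $\omega_i$ by
\[
\omega_i+t\cdot v_i(\view_i(\omega))
\]
and leaves the other coordinates unchanged. We call $i$ the \emph{index} of the move, and we call the move \emph{nonzero} if $t\ne0$.

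\paragraph*{The graph.}
The \emph{line} and the \emph{plane} of type $i$ through $\omega$ are, respectively,
\[
\{T_i^t\omega: t\in\F_q\}\qquad\text{and}\qquad\{T_i^tT_{i+1}^{t'}\omega: t,t'\in\F_q\}.
\]
Neither $\view_i$ nor $\view_{i+1}$ contains coordinate $i$ or coordinate $i+1$. So the two vectors $v_i(\view_i(\cdot))$ and $v_{i+1}(\view_{i+1}(\cdot))$ are unchanged by moves of index $i$ or $i+1$. It follows that the lines of each type partition $\Omega$, and so do the planes of each type. Moreover, a plane of type $i$ is a $q\times q$ grid. Its rows are lines of type $i$, its columns are lines of type $i+1$, and each row meets each column in exactly one point.

Let $X_0$ be the host whose vertices are the planes and whose edges are the lines, where a line of type $i$ joins the plane of type $i-1$ and the plane of type $i$ that contain it. It has $L|\Omega|/q$ edges and no loops. For every point $\omega$, the $L$ lines through $\omega$ form an $L$-cycle $C(\omega)$.

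We keep only some of these cycles. A \emph{word} is a sequence of nonzero moves. A word is \emph{reduced} if between any two of its moves with the same index $i$ there is a move whose index is far from $i$. A word \emph{repeats at $\omega$} if, when its moves are applied in order starting from $\omega$, some move gives its coordinate a value that this coordinate had earlier (possibly its initial value). A point $\omega$ is \emph{good} if no reduced word of length at most $\ell$ repeats at $\omega$. We define
\[
X=\bigcup_{\omega\text{ good}}C(\omega).
\]

\paragraph*{Runtime.}
There are $L(q-1)$ nonzero moves, and hence at most $(Lq)^\ell$ words of length at most $\ell$. We try each of them at each point. Listing the lines and planes through every point takes $O(|\Omega|q^2)$ time. The total is $O(|\Omega|q^\ell)$.

\paragraph*{Each point is likely to be good.}
We first bound the probability for a single word.

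\begin{claim}\label{clm:fresh}
A fixed reduced word of length at most $\ell$ repeats at a fixed point with probability at most $\ell^2/(|K|-1)$.
\end{claim}
\begin{proof}
Apply the moves in order, revealing the values of the functions $v_i$ only when they are needed. Suppose no repetition has occurred so far, and let $T_i^t$ be the next move. Consider any earlier move of index $i$. Since the word is reduced, some coordinate far from $i$ has changed after that move. As there was no repetition, this coordinate has not returned to the value it had at that time. So the current $\view_i$ differs from the one used by that move.

Hence $v_i$ is now evaluated at a new argument, and its value is uniform in $K\setminus\{0\}$ given everything revealed so far. Since $t\ne0$, the new value of coordinate $i$ is uniform among the $|K|-1$ values other than the current one. The coordinate has had at most $\ell$ values. So this move causes the first repetition with probability at most $\ell/(|K|-1)$, and we sum over the moves.
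\end{proof}

By a union bound over the words, a fixed point fails to be good with probability at most
\[
\frac{(Lq)^\ell\,\ell^2}{q^{\ell+1}-1}=O(1/q).
\]
This is at most $1/10$ for large $q$, which proves the first property.

\paragraph*{Every short cycle is honest.}
Suppose $X$ has a cycle of length $\lambda\le\ell$ that is not honest. List its edges in order as $e_0,e_1,\dots,e_\lambda=e_0$. By the definition of $X$, some good point $\omega^0$ lies on $e_0$. We will find a reduced word of length at most $\ell$ that repeats at $\omega^0$, which is a contradiction.

Let $j_s$ be the type of $e_s$. Let $\sigma_s=+1$ if the cycle traverses $e_s$ from its plane of type $j_s-1$ to its plane of type $j_s$, and let $\sigma_s=-1$ otherwise. Put
\[
a_s=j_s-\sigma_s\in\Z_L.
\]
For $s=1,\dots,\lambda$, we define a point $\omega^s$ on $e_s$ by applying one move to $\omega^{s-1}$. We call this \emph{step $s$}. Write $j=j_{s-1}$ and $\sigma=\sigma_{s-1}$. The vertex that the cycle visits between $e_{s-1}$ and $e_s$ is a grid made of lines of types $j$ and $j+\sigma$, so there are two cases.
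\begin{itemize}
\item \textbf{Straight step: $j_s=j+\sigma$ and $\sigma_s=\sigma$.} Let $\omega^s$ be the common point of $e_{s-1}$ and $e_s$. It is obtained from $\omega^{s-1}$ by a move of index $j$, which may be zero.
\item \textbf{Turn: $j_s=j$ and $\sigma_s=-\sigma$.} Let $\omega^s$ be the common point of $e_s$ and the line of type $j+\sigma$ through $\omega^{s-1}$. It is obtained from $\omega^{s-1}$ by a move of index $j+\sigma$. This move is nonzero, because $e_{s-1}$ and $e_s$ are distinct lines of the same type and so are disjoint.
\end{itemize}
In both cases the move of step $s$ has index $a_s$, and
\begin{equation}\label{eq:index}
a_s=\begin{cases}
a_{s-1}+\sigma_{s-1}&\text{if step $s$ is straight,}\\
a_{s-1}+2\sigma_{s-1}&\text{if step $s$ is a turn.}
\end{cases}
\end{equation}
The next claim is the only place where we use that the cycle is not honest.

\begin{claim}\label{clm:run}
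Let $0\le s<s+u\le\lambda$. Suppose that none of the steps $s+1,\dots,s+u$ makes a nonzero move whose index is far from $a_s$. Then all these steps are straight, and $u\le r-2$.
\end{claim}
\begin{proof}
We show by induction on $w=1,\dots,\min(u,r-1)$ that step $s+w$ is straight. Suppose steps $s+1,\dots,s+w-1$ are straight and step $s+w$ is a turn. Then its move is nonzero, and by \eqref{eq:index} it has index $a_s+(w+1)\sigma_s$. This is far from $a_s$ since $2\le w+1\le r$, contrary to the assumption. So the step is straight and has index $a_s+w\sigma_s$. For $w\ge2$ this index is far from $a_s$, so the move must be zero.

It remains to exclude $u\ge r-1$. In that case $\omega^{s+1}=\omega^{s+2}=\dots=\omega^{s+r-1}$, so this point lies on $e_{s+1},\dots,e_{s+r-1}$. It also lies on $e_s$, because step $s+1$ is straight. These $r$ edges have types $j_s,j_s+\sigma_s,\dots,j_s+(r-1)\sigma_s$. So the cycle is honest, a contradiction.
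\end{proof}

Let $W$ be the word formed by the nonzero moves among steps $1,\dots,\lambda$. It has length at most $\ell$ and takes $\omega^0$ to $\omega^\lambda$.

\emph{The word $W$ is reduced.} Suppose two steps $s$ and $s+u$ have the same index, and no step between them makes a nonzero move whose index is far from $a_s$. Step $s+u$ does not make one either, since its index is $a_s$. By Claim~\ref{clm:run} and \eqref{eq:index}, we have $a_{s+u}=a_s+u\sigma_s$ with $1\le u\le r-2<L$. So $a_{s+u}\ne a_s$, a contradiction.

\emph{The word $W$ repeats at $\omega^0$.} We first show that $W$ has a move whose index is not $j_0$. Otherwise, since $j_0=a_0+\sigma_0$ is not far from $a_0$, Claim~\ref{clm:run} applies with $s=0$ and $u=\lambda$. Then all steps are straight and $\lambda\le r-2$, so $j_\lambda=j_0+\lambda\sigma_0\ne j_0$. This is impossible, as $e_\lambda=e_0$.

So $W$ has a move of some index $i\ne j_0$. Both $\omega^0$ and $\omega^\lambda$ lie on $e_0$, which has type $j_0$, so they agree in coordinate $i$. The last move of index $i$ in $W$ therefore restores the initial value of this coordinate, and $W$ repeats at $\omega^0$.

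This contradicts the choice of $\omega^0$ as a good point, and proves the second property.
\end{proof}

\subsection{Undirected $k$-approximation hardness from $r$-Simplex}\label{sec:reduction}

Building the host takes longer than examining all of its points. This does no harm, because the host is independent of the input. We build a small host once, and reuse it on many pieces of the instance.

\begin{proof}[Proof of Theorem~\ref{thm:undirected}]
Let $L=2r$ and $\ell=kL$, and put $\kappa=L(\ell+1)=4r^2k+2r$, so that $|\Omega|=q^\kappa$. We may assume that $N$ is large. By Bertrand's postulate there is a prime $q$ such that
\[
B=|K|^2=q^{2(\ell+1)}
\]
satisfies $B\le\sqrt N$ and $B=\Theta(\sqrt N)$. Note that $B^r=|\Omega|$.

\paragraph*{The algorithm.}
\begin{enumerate}
\item Construct the host $X$ of Lemma~\ref{lem:host}, and store one point of each edge. Store each $E_i$ as a table.

\item Split each $U_i$ into $\lceil N/B\rceil$ blocks of size $B$, padding with vertices that belong to no hyperedge. Identify each block with $K^2$ in a fixed way.

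\item\label{step:subgraph} For every choice of one block from each $U_i$, do the following. Identify a point $\omega$ with the tuple $x(\omega)$ of vertices from these blocks given by
\[
x(\omega)_i=(\omega_i,\omega_{i+r}),\qquad 0\le i<r.
\]
This is a bijection between $\Omega$ and the product of the blocks. On an edge of type $i$ or $i+r$, the subtuple $(x(\omega)_j)_{j\ne i}$ is the same for all points $\omega$. Keep the edge if this subtuple is in $E_i$. Let $X'$ be the graph of the kept edges, and compute a $k$-approximation $\hat g$ of its girth, with error probability at most $N^{-r-1}$.

\item Accept if $\hat g\le\ell$ for some choice of blocks. Otherwise, reject.
\end{enumerate}
With probability $1-o(1)$ all the approximations are correct. We assume this in the two cases below.

\paragraph*{YES case.}
Fix a simplex. It equals $x(\omega)$ for some choice of blocks and some point $\omega$, neither of which depends on the randomness of $X$. With probability at least $9/10$, the point $\omega$ lies on all edges of some $L$-cycle of $X$. Since $x(\omega)$ satisfies every constraint, all these edges are kept. Then $X'$ has girth at most $L$, so $\hat g\le kL=\ell$ and we accept.

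\paragraph*{NO case.}
Suppose we accept. Then some $X'$ has a cycle of length at most $\ell$, which is honest by Lemma~\ref{lem:host}. So some point $\omega$ lies on $r$ kept edges of consecutive types. These types cover all residues modulo $r$. Hence $(x(\omega)_j)_{j\ne i}\in E_i$ for every $i$, and $x(\omega)$ is a simplex. Thus we reject when there is no simplex.

\paragraph*{Runtime.}
The tables take $O(N^{r-1})$ time. The host takes $O(B^rq^\ell)=O(B^{r+1})$ time, which is $O(N^{r-1})$ because $B\le\sqrt N$ and $r\ge3$. There are $O(N^r/q^\kappa)$ choices of blocks. For each of them, $X'$ has $O(q^{\kappa-1})$ edges and is found by one pass over the edges of $X$. So Step~\ref{step:subgraph} takes total time
\[
O\!\left(\frac{N^r}{q^\kappa}\cdot q^{(\kappa-1)(1+\gamma)}\log N\right)
=O\!\left(\frac{N^r\log N}{q^{1-(\kappa-1)\gamma}}\right).
\]
Since $\gamma<1/(\kappa-1)$ and $q=\Theta(N^{1/(4\ell+4)})$, this is $O(N^{r-\delta})$ for some $\delta>0$. For $r=4$ we have $\kappa-1=64k+7$.
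\end{proof}

\begin{remark}
Subdividing each edge of $X'$ once doubles both the girth and the number of edges, and gives a graph with $m\le2n$. So Theorem~\ref{thm:undirected} holds even for algorithms that only handle such sparse graphs.
\end{remark}

\appendix

\section{Distance oracle hardness from $r$-Simplex}\label{sec:oracles}

A distance oracle with stretch $k$ answers a query $(u,v)$ with a number between $d(u,v)$ and $k\cdot d(u,v)$. Lower bounds of the following form were first proved from $3$SUM or APSP in \cite{ABKZ22}, and the $3$SUM-based bounds of \cite{ABF23,JX23} have better constants than ours. See \cite{KRV26} for recent algorithms when the queries are given in advance. Our host shows that such a bound also follows from Hypothesis~\ref{hyp:simplex}.

\begin{theorem}
Under Hypothesis~\ref{hyp:simplex}, for every integer $k\ge1$ and every $0\le\gamma<1/(64k+7)$, there is no distance oracle for undirected unweighted graphs with stretch $k$, preprocessing time $O(m^{1+\gamma})$ and query time $O(m^\gamma)$.
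\end{theorem}

\begin{proof}
Run the algorithm of Section~\ref{sec:reduction} with $r=4$, replacing each girth computation by the following test. Delete the edges of type $0$ from $X'$ and build an oracle for the remaining graph. Query the two endpoints of every deleted edge, answering $\infty$ directly if an endpoint has become isolated. Accept if some answer is at most $k(L-1)$. If the oracle is randomized, take the median answer of $O(\log N)$ independent copies.

In the YES case, the point $\omega$ of a fixed simplex is good with probability at least $9/10$, and then $C(\omega)\subseteq X'$. This cycle has exactly one edge of type $0$. Its endpoints remain at distance at most $L-1$, so we accept.

In the NO case, every $X'$ has girth greater than $\ell=kL$. So the endpoints of each deleted edge are at distance at least $kL$ in the remaining graph, and we reject.

Each test makes $O(q^{\kappa-1})$ queries to a graph with $O(q^{\kappa-1})$ edges. It takes $O(q^{(\kappa-1)(1+\gamma)}\log N)$ time, so the runtime analysis is unchanged.
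\end{proof}

\end{document}
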